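\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{Convergence of fixed-point shrinkage algorithms for\\ matrix completion up to the largest recoverable rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $m\times n$ matrix of rank $r$ has $r(m+n-r)$ degrees of freedom. When a fixed fraction of its entries is known, this count limits the recoverable rank to a number $r_{\max}$ that is proportional to $n$. Fixed-point methods have long been observed to come close to $r_{\max}$, but the known guarantees stop at ranks of order $n/\log n$ for random sampling patterns and $\sqrt n$ for expanders. We prove that $r_{\max}$ is asymptotically attained, at every fixed sampling ratio and aspect ratio, for matrices with uniformly random singular vectors. The algorithm is a singular value shrinkage iteration that does not need the rank. On every quasirandom pattern, including deterministic ones, it reaches any fixed accuracy in a bounded number of iterations and is stable for matrices that are only approximately of low rank. On a random pattern, and under a mild bound on the condition number, a final hard thresholding phase converges to the exact matrix. Neither guarantee can hold beyond the count.
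\end{abstract}

\noindent{\bf Key words.} Matrix Completion, Fixed-Point Method, Singular Value Shrinkage, Phase Transition, Quasirandom Graph

\noindent{\bf AMS subject classifications.} Primary, 15A83; Secondary, 15B52, 90C26

\section{Introduction}
The subject of this paper is the matrix completion problem
\begin{equation}\label{mc}
\min\ \rank(X)\quad\text{s.t.}\quad X_{ij}=M_{ij},\ (i,j)\in\Omega,
\end{equation}
where $M\in\R^{m\times n}$, $m\le n$, and $\Omega$ is the pattern of known entries. The problem arises in collaborative filtering, sensor localization and system identification, and it is NP-hard for general data. Let $q$ be the fraction of known entries. The matrices of rank $r$ form a manifold of dimension $\alpha_r mn$, where
\[
\alpha_r:=\frac{r(m+n-r)}{mn}=1-\Big(1-\frac rm\Big)\Big(1-\frac rn\Big).
\]
The largest rank that one can hope to recover is therefore $r_{\max}:=\max\{r:\alpha_r\le q\}$. For square matrices $r_{\max}\approx(1-\sqrt{1-q})n$. Thus half of the entries might determine a matrix of rank $0.29n$.

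Most of the theory for \eqref{mc} concerns its nuclear norm relaxation, beginning with \cite{CR,CT}. The best results, due to Hariri \cite{Har} and Yan et al.\ \cite{Yan}, give exact recovery from a random pattern when $q\ge C\mu r\log n/m$, where $\mu$ is the coherence. Nearly the same is known for nonconvex methods \cite{CLY}. These conditions cannot be met when $r\gg n/\log n$, even if $q=0.99$. For a deterministic expander pattern, the guarantees of \cite{BJ,HSS} need a degree of order $r^2$, and hence $r=O(\sqrt n)$. In the related problem of graph rigidity, where no algorithm is asked for, expanders are known to be rigid up to a small constant fraction of the dimension allowed by counting \cite{KLM}. The nuclear norm is not expected to reach $r_{\max}$, since it falls short even for Gaussian measurements \cite{DGM}.

Computation suggests that other methods do reach it. Ma, Goldfarb and Chen \cite{MGC} and Goldfarb and Ma \cite{GM} found that their fixed-point algorithm FPCA succeeds at ranks very close to $r_{\max}$. Similar behavior was later reported for several other algorithms \cite{TW,RG,BNZ}. Goldfarb and Ma proved convergence of variants of FPCA under the restricted isometry condition $\delta_{3r}<1/\sqrt8$. That theory does not explain the observation. The condition requires at least $\min\{3r,m\}n$ measurements, and it fails for every incomplete pattern of entries.

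Our main contribution is a proof that a fixed-point shrinkage iteration attains $r_{\max}$ asymptotically. Let $M$ have uniformly random singular vectors, and let $q\ge\alpha_r+\eps$ for any fixed $\eps>0$.
\begin{itemize}
\item On \emph{every} quasirandom pattern of density $q$, the squared error decreases at the rate
\begin{equation}\label{lam}
\lambda_r(q):=\frac{\alpha_r(1-q)}{(1-\alpha_r)q},
\end{equation}
down to a multiple of the squared error of the best rank-$r$ approximation plus an arbitrarily small term (Theorem \ref{thm:det}). Note that $\lambda_r(q)<1$ exactly when $q>\alpha_r$.
\item On a random pattern, a matrix of rank $r$ with condition number at most $\exp((\log n)^{1/6})$ is recovered exactly, at a cost of polylogarithmically many singular value decompositions (SVDs) per digit (Theorem \ref{thm:exact}).
\item If $q\le\alpha_r-\eps$, no method has either property (Proposition \ref{prop:lower}).
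\end{itemize}

Several ideas in the algorithm are known. The link between recovery thresholds and worst-case denoising is from \cite{DJM,DGM}, and Romanov and Gavish \cite{RG} used it to approach $r_{\max}$ empirically with Gaussian measurements. Divergence-free denoisers come from orthogonal approximate message passing \cite{MP} and were applied to rank minimization in \cite{TARM}. Our shrinkage function is a smoothed and rescaled form of the rotationally invariant estimators in \cite{Stein,BABP,Tro,PM}. Rigorous analyses of such iterations, for example \cite{BMN,FRSS}, assume a Gaussian or rotationally invariant measurement operator, so they do not cover entry sampling.

Our proofs have three main ingredients. The first is a deterministic inequality for the shrinkage operator in which $\alpha_r$ appears with the sharp constant. The second is an argument by symmetry and concentration showing that the iterates hardly depend on whether a given entry was sampled. The third transfers the result from random patterns to all quasirandom ones.

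{\bf Notation.} We fix $\eps\in(0,1/2)$ and assume throughout that $\eps n\le m\le n$ and that $n$ is large in terms of $\eps$. The letters $C,c$ denote positive constants that depend only on $\eps$ and may change from line to line. We put $N:=mn$ and $\ell:=(\log n)^{1/5}$. The spectral and Frobenius norms are $\|\cdot\|_2$ and $\|\cdot\|_F$, the entrywise product is $\circ$, and $\one$ is the all-ones matrix. The indicator matrix of $\Omega$ is $\one_\Omega$, and $P_\Omega Z:=\one_\Omega\circ Z$. We index positions by $e=(i,j)$ and view a linear operator $A$ on $\R^{m\times n}$ as an $N\times N$ matrix, with operator norm $\|A\|$ and largest absolute entry $\|A\|_{\max}$. For a random variable, $\tn{f}$ denotes its $L^{\log n}$ norm.

{\bf Outline.} Section 2 describes the model and the probabilistic tools. Section 3 introduces the shrinkage operator and the algorithm. We prove convergence for random patterns in Section 4 and for deterministic patterns in Section 5. Section 6 is devoted to exact recovery, and Section 7 discusses cost and limitations. Three propositions are proved in the Appendix.

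\section{Rotationally Invariant Matrices}
In our analysis, invariance of the unknown matrix takes the place of the restricted isometry property.

\begin{definition}\label{def:model}
A matrix $M$ follows the \emph{random orthogonal model} if $M=UM_0V^\top$, where $M_0$ is fixed, $\|M_0\|_2\le\sqrt n$, and $U,V$ are independent and uniformly distributed on $SO(m)$ and $SO(n)$. The pattern is independent of $(U,V)$. We write $M_r$ for the best rank-$r$ approximation of $M$, with ties broken by a fixed SVD of $M_0$.
\end{definition}

This is the model of \cite{CR}, and the bound on $\|M_0\|_2$ only fixes the scale. The case of the full orthogonal groups follows by conditioning on the two determinants. Products of Gaussian factors, the test matrices of \cite{GM}, are covered by rescaling and conditioning on the singular values.

\begin{definition}\label{def:w}
A \emph{Bernoulli$(q)$ pattern} contains each position independently with probability $q$. Let $q\ge\eps$ and $\eta\in(0,1)$. The \emph{smoothed weights} of such a pattern are $w_e:=(\one_\Omega)_e\min\{1,\vartheta_e/\eta\}$, where the $\vartheta_e$ are independent and uniform on $[0,1]$. Their mean is $\bar q:=(1-\eta/2)q$.
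\end{definition}

We measure gradients in $(U,V,w)$ with the metric $n\|dU\|_F^2+n\|dV\|_F^2+\|dw\|_F^2$, and we write $\partial_e$ for $\partial/\partial w_e$. In this metric, $SO(m)$ and $SO(n)$ satisfy logarithmic Sobolev inequalities with constant $C$ \cite[Chapter 5]{Mec}. Each $w_e$ is a $C/\eta$-Lipschitz function of a standard Gaussian variable. Tensorization and the moment inequality of Aida and Stroock give the following.

\begin{theorem}[\cite{AS}]\label{thm:conc}
Let $f(U,V,w)$ be locally Lipschitz and let $t\ge2$. For every fixed $w$,
\begin{equation}\label{c1}
\|f-\E f\|_{L^t}\le C\sqrt t\,\big\|\,|\nabla_{U,V}f|\,\big\|_{L^t}.
\end{equation}
For smoothed weights and any bounded function $\chi$,
\begin{align}
\|f-\E f\|_{L^t}&\le C\eta^{-1}\sqrt t\,\big\|\,|\nabla f|\,\big\|_{L^t},\label{c2}\\
|\operatorname{Cov}(\chi(w_e),f)|&\le C\eta^{-1}\sup|\chi|\ \|\partial_ef\|_{L^2}.\label{c3}
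\end{align}
\end{theorem}

Here \eqref{c3} is the Cauchy--Schwarz inequality combined with the case $t=2$ for the single variable $w_e$. We also use two elementary facts. A maximum of $n^C$ variables has $\tn\cdot$ norm at most $e^C$ times the largest of their norms, and $|f|\le e^{10}\tn f$ with probability at least $1-n^{-10}$.

\begin{theorem}[Theorems 1.6 and 1.1 in \cite{Tropp}]\label{thm:tropp}
Let $Z_i$ be independent random matrices with $\|Z_i\|_2\le B$.

(a) If they are $m\times n$ with mean zero, and $\sum\E Z_iZ_i^\top$ and $\sum\E Z_i^\top Z_i$ have norm at most $v$, then
$\Pr(\|\sum Z_i\|_2\ge t)\le(m+n)\exp(-t^2/(2v+Bt))$.

(b) If they are $d\times d$ and positive semidefinite, and $\sum\E Z_i=\mu I$, then $\sum Z_i\succeq\mu I/2$ with probability at least $1-d\exp(-\mu/(8B))$.
\end{theorem}

The next proposition states precisely why $r_{\max}$ cannot be exceeded. A decoder is any measurable function $X$ of $P_\Omega M$.

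\begin{proposition}\label{prop:lower}
(a) If $|\Omega|<\alpha_rN$, then the matrices of rank $r$ that a decoder recovers exactly form a null set of the rank-$r$ manifold.

(b) Let $|\Omega|\le(\alpha_r-\eps)N$ and $\gamma\ge1$. There is $\delta=\delta(\eps,\gamma)>0$ such that no decoder satisfies $\|X-M\|_F^2\le\gamma\|M-M_r\|_F^2+\delta N$ with probability at least $1-\eps/4$ for every $M_0$.
\end{proposition}

To treat deterministic patterns we need a consequence of two standard facts about subgraph densities, namely their linear independence and the counting lemma \cite{Lov}.

\begin{proposition}\label{prop:poly}
For every $d$ there is $K$ with the following property for $m\ge K$. Let $f$ be a polynomial of degree at most $d$ on $\{0,1\}^{m\times n}$, with $|f|\le1$, that is invariant under permutations of the rows and of the columns. If $\Omega$ is any pattern and $\Omega'$ is Bernoulli$(q)$, then
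\[
|f(\one_\Omega)-\E f(\one_{\Omega'})|\le K\big(N^{-1/2}\|\one_\Omega-q\one\|_2+1/m\big).
\]
\end{proposition}

Both propositions are proved in the Appendix.

\section{Matrix Shrinkage Revisited}
Let $Y=\sum_{i\le m}\sigma_iu_iv_i^\top$ be an SVD with decreasing singular values. The algorithms of \cite{GM} alternate a gradient step with the hard thresholding operator $R_r(Y):=\sum_{i\le r}\sigma_iu_iv_i^\top$ and the soft shrinkage operator $S_\zeta(Y):=\sum_i(\sigma_i-\zeta)_+u_iv_i^\top$. We use an operator in which the amount of shrinkage depends on the whole spectrum.

\begin{definition}\label{def:F}
For $b>0$ let $\phi(x):=x/(x^2+b^2)$ and $\psi(x):=b/(x^2+b^2)$. Put
\[
x_i:=\frac{\sigma_i}{\sqrt n},\qquad a:=\frac{n-m}n,\qquad \nu:=\frac1{2n}\sum_{i\le m}(\delta_{x_i}+\delta_{-x_i}),\qquad h:=a\phi+2\phi*\nu .
\]
Let $h[x,y]:=(h(x)-h(y))/(x-y)$, with $h[x,x]:=h'(x)$. The \emph{divergence-free shrinkage operator} is
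\begin{equation}\label{F}
F(Y):=Y-\frac{m}{\sqrt n\,\Delta}\sum_{i\le m}h(x_i)u_iv_i^\top,\qquad
\Delta:=\iint h[x,y]\,d\nu\,d\nu+a\int h[x,0]\,d\nu .
\end{equation}
\end{definition}

The definition does not involve a rank. Nevertheless, the residual of $F$ is controlled by that of $R_r$ for all $r$ at once.

\begin{theorem}\label{thm:res}
There is $b_0=b_0(\eps)\in(0,1)$ such that for $b\le b_0$, every $Y$ and every $r\ge0$ with $\alpha_r\le1-\eps$,
\begin{equation}\label{res}
\|Y-F(Y)\|_F^2\le\frac{1+Cb^{1/3}}{(1-\alpha_r)^2}\,\|Y-R_r(Y)\|_F^2+bN .
\end{equation}
Moreover, $0<1/\Delta\le C(1+\|Y\|_F^2/N)$.
\end{theorem}

The proof uses the quantity $\G(\nu):=2\Delta-\int h^2d\nu$, which makes sense for every finite symmetric measure $\nu$ with $a$ held fixed. It is a smoothed rectangular version of the free Fisher information. The next lemma is the counterpart of Voiculescu's cubic formula for the latter \cite{Voi}.

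\begin{lemma}\label{lem:cubic}
We have
\begin{equation}\label{cubic}
\begin{split}
\G(\nu)={}&4b\iiint\psi(x-y)\psi(y-z)\psi(z-x)\,d\nu\,d\nu\,d\nu\\
&+6ab\iint\psi(x)\psi(y)\psi(x-y)\,d\nu\,d\nu+a^2\int(\phi^2+2\psi^2)\,d\nu .
\end{split}
\end{equation}
In particular, $\G$ is increasing in $\nu$. The first term is at least $4\int(\phi*\nu)^2d\nu$.
\end{lemma}
\begin{proof}
Clearing denominators verifies the identities
\begin{gather}
\phi[x,y]=\psi(x)\psi(y)-\phi(x)\phi(y),\label{id1}\\
\sum_{\rm cyclic}\big(\psi(x-z)\psi(y-z)-2\phi(x-z)\phi(y-z)\big)=3b\,\psi(x-y)\psi(y-z)\psi(z-x).\label{id2}
\end{gather}
Let $\bar\nu:=\nu+\frac a2\delta_0$, so that $h=2\phi*\bar\nu$. By \eqref{id1},
\[
\Delta+\tfrac{a^2}4h'(0)=\iint h[x,y]\,d\bar\nu\,d\bar\nu=2\int\big((\psi*\bar\nu)^2-(\phi*\bar\nu)^2\big)d\bar\nu .
\]
Since $h(0)=0$, it follows that
\[
\G(\nu)=4\int\big((\psi*\bar\nu)^2-2(\phi*\bar\nu)^2\big)d\bar\nu-\tfrac{a^2}2h'(0).
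\]
By \eqref{id2}, the first term here is the first term of \eqref{cubic} with $\bar\nu$ in place of $\nu$. When it is expanded in powers of $a$, its quadratic and cubic terms are $3a^2\int\psi^2d\nu$ and $a^3/(2b^2)$. As $h'(0)=a/b^2+2\int(\psi^2-\phi^2)d\nu$, we obtain \eqref{cubic}.

Now put $\Phi:=\phi*\nu$ and $\Psi:=\psi*\nu$. The first term of \eqref{cubic} equals $4\int(\Psi^2-2\Phi^2)d\nu$, so we must show that $\int(\Psi^2-3\Phi^2)d\nu\ge0$. Let $g(z):=\int(z-y)^{-1}d\nu(y)$. Then $g(x+\mathrm ib)=\Phi-\mathrm i\Psi$, and we write $g(x+\mathrm ib/2)=\Phi_1-\mathrm i\Psi_1$. Let $\varpi$ be the Poisson kernel at height $b/2$, so that $\Psi_1=\pi\varpi*\nu$. The Poisson formula for $g$ and $g^2$ gives $\Phi=\varpi*\Phi_1$ and $\Psi^2-\Phi^2=\varpi*(\Psi_1^2-\Phi_1^2)$. By Jensen's inequality and Cauchy's theorem,
\[
\int(\Psi^2-3\Phi^2)\,d\nu\ge\frac1\pi\int(\Psi_1^2-3\Phi_1^2)\Psi_1\,dx=\frac1\pi\operatorname{Im}\int g(x+\mathrm ib/2)^3dx=0.\qedhere
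\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Write $\G=\G(\nu)$. By Lemma \ref{lem:cubic}, $2\Delta\ge\G>0$. Since $\G\int h^2d\nu\le\Delta^2$,
\begin{equation}\label{resG}
\|Y-F(Y)\|_F^2=\frac{m^2}{\Delta^2}\int h^2d\nu\le\frac{m^2}{\G}.
\end{equation}
It suffices to bound $m^2/\G$ by the right side of \eqref{res}, as the case $r=0$ then also bounds $1/\Delta$. We may assume that $\G\le1/b$.

Let $\nu'$ be the part of $\nu$ that comes from the $m-r$ smallest singular values. Its mass is $\mu:=(m-r)/n$ and its second moment is $s:=\|Y-R_r(Y)\|_F^2/n^2$. Put
\[
\Phi:=\phi*\nu',\qquad\Psi:=\psi*\nu',\qquad\omega:=b\sup\Psi,\qquad I:=\int(\phi^2+\psi^2)\,d\nu'=\Psi(0)/b .
\]
Lemma \ref{lem:cubic} gives $\G\ge\G(\nu')\ge4\int\Phi^2d\nu'+a^2I$. The first term of \eqref{cubic} also shows that an interval of length $b$ has $\nu'$-mass at most $(2b^2\G)^{1/3}$. Summing over such intervals gives $\omega\le7b^{1/3}$.

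We have $x\phi(x)=1-b\psi(x)$ and $\int\phi\,d\nu'=0$. Hence, by symmetrization and \eqref{id1},
\begin{align*}
2\int\phi\Phi\,d\nu'&=\iint\big(1-b\psi(x-y)\big)\big(\psi(x)\psi(y)-\phi(x)\phi(y)\big)\,d\nu'd\nu'\\
&\le\Psi(0)^2+\int b\Psi\phi^2\,d\nu'\le2\omega I .
\end{align*}
Let $a':=(a-2\omega)_+$ and $h_1:=2\Phi+a'\phi$. Then
\[
\int h_1^2\,d\nu'\le4\int\Phi^2d\nu'+(a'^2+4a'\omega)I\le\G .
\]
On the other hand, since $\mu+a\le1$,
\[
\int xh_1\,d\nu'=\iint\big(1-b\psi(x-y)\big)d\nu'd\nu'+a'\int(1-b\psi)\,d\nu'\ge\mu(\mu+a)-3\omega .
\]
Now $\mu(\mu+a)=(1-\alpha_r)m/n\ge\eps^2$. The Cauchy--Schwarz inequality yields
\[
s\,\G\ge(1-Cb^{1/3})(1-\alpha_r)^2m^2/n^2,
\]
which is the required bound on $m^2/\G$.
\end{proof}

The normalization by $\Delta$ makes the Jacobian of $F$ almost traceless. The following proposition is proved in the Appendix.

\begin{proposition}\label{prop:smooth}
Let $b\le b_0$. The map $F$ is smooth, and $F(O_1YO_2^\top)=O_1F(Y)O_2^\top$ for orthogonal $O_1,O_2$. If $\rho\ge1$ and $\|Y\|_F\le\rho n$, then with $\Theta:=(2\rho/b)^C$,
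\[
\|F'(Y)\|\le\Theta,\qquad\|F''(Y)\|\le\Theta n^{-1/2},\qquad|\Tr F'(Y)|\le\Theta n .
\]
\end{proposition}

\begin{algorithm}[Fixed-Point Divergence-Free Shrinkage, FPDS]\label{alg:1}
Given weights $w\in[0,1]^{m\times n}$ supported on $\Omega$ and numbers $\bar q\in[\eps,1]$ and $b\le b_0$, set $X^0:=0$. For $k=0,1,\dots$ set
\[
Y^k:=X^k+\bar q^{-1}\,w\circ(M-X^k),\qquad X^{k+1}:=F(Y^k).
\]
\end{algorithm}

\section{FPDS with a Random Pattern}
Let $\xi:=w/\bar q-\one$, and let $D$ be the diagonal operator $Z\mapsto\xi\circ Z$. We write
\[
E^k:=M-X^k,\qquad W^k:=DE^k,\qquad J_k:=F'(Y^k),\qquad\text{so that}\quad Y^k=M+W^k .
\]
The iteration has the following symmetry. Let $O_1\in SO(m)$ and $O_2\in SO(n)$ be signed permutation matrices. Replace $(U,V)$ by $(O_1U,O_2V)$ and permute $w$ accordingly, without signs. Then each iterate $Z$ becomes $O_1ZO_2^\top$, and $D$ and $J_k$ are conjugated by this map. We call any operator with this behavior \emph{equivariant}. If $O_1$ and $O_2$ are diagonal, then $w$ is unchanged.

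\begin{lemma}\label{lem:fixed}
Fix $w$ and let $j\le k$. Then $E^j$ and $Y^j$ have mean zero and Frobenius norm at most $C^{k+1}n$. They are Lipschitz functions of $(U,V)$ with constant $(2^{k+1}/b)^{C(k+1)}$.
\end{lemma}
\begin{proof}
Changing the signs of two rows shows that the means vanish. The norm bound follows from $\|D\|\le1/\eps$ and \eqref{res} with $r=0$. Since $M$ is $2$-Lipschitz in $(U,V)$, the last claim follows from Proposition \ref{prop:smooth} and the chain rule.
\end{proof}

In the rest of this section $w$ and $\bar q$ are as in Definition \ref{def:w}, we assume that $b,\eta\ge e^{-\ell}$, and all iteration indices are at most $\ell+1$. The symbol $\Gamma$ stands for a quantity of the form $e^{C\ell^2}$. Note that $\Gamma^{\ell^2}=n^{o(1)}$. Since $w_e^2\le w_e$,
\[
\E\xi_e=0,\qquad\tau:=\E\xi_e^2\le(1-\bar q)/\bar q .
\]

Let $\mathcal E$ be the event that $|E^k_e|\le\Gamma$ and $\|Y^k\|_2\le\Gamma\sqrt n$ for all $e$ and $k$. Then
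\begin{equation}\label{good}
\Pr(\mathcal E^c)\le\exp(-\tfrac12e^{\ell^2}).
\end{equation}
For the entries, this follows from Lemma \ref{lem:fixed} and \eqref{c1} with $t=e^{\ell^2}$. For the norms, we take $t=10n$ and use the standard bound $\|Z\|_2\le2\max x^\top Zy$, where the maximum is over a net of $9^{m+n}$ pairs of unit vectors. Every random quantity below is at most $n^{C\ell}$ everywhere, so $\mathcal E^c$ contributes less than $n^{-10}$ to its $\tn\cdot$ norm.

Differentiating the iteration with respect to $w$ gives
\begin{equation}\label{dY}
dY^k=\bar q^{-1}\sum_{s=0}^k(-1)^{k-s}(DJ_{k-1})\cdots(DJ_s)(E^s\circ dw).
\end{equation}
Hence the full differential of $Y^k$, and also of $E^k$, has norm at most $\Gamma$ on $\mathcal E$.

\begin{definition}
A \emph{letter} is a smooth equivariant operator $A(U,V,w)$ such that, on $\mathcal E$,
\[
\|A\|\le\Gamma,\qquad\|dA\|\le\Gamma n^{-1/2},\qquad|\Tr A|\le\Gamma n,
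\]
and such that $\|A\|+\|dA\|\le n^C$ everywhere. Here $\|dA\|$ is the largest operator norm of a derivative in a unit direction. A \emph{word} of length $j$ is a product $A_1DA_2\cdots DA_j$ in which the $A_i$ are letters.
\end{definition}

By Proposition \ref{prop:smooth}, each $J_k$ is a letter. The next lemma is what allows all iterations to use the same entries.

\begin{lemma}\label{lem:word}
Let $\W$ be a word of length at most $3\ell$, and let $\W_{e\cdot}\in\R^N$ be any of its rows. Then
$\tn{\,\|\W\|_{\max}}\le n^{-2/5}$ and $\tn{\,\|d\W_{e\cdot}\|\,}\le n^{-2/5}$.
\end{lemma}
\begin{proof}
Let $\pi_j$ be the larger of $n^{-1/2}$ and the supremum of $\tn{\,\|\W\|_{\max}}$ over words of length at most $j$. Take a word $\W$ of length $j$ and differentiate its row $e$ in a unit direction. If the derivative falls on a letter, the resulting term has norm at most $\Gamma^\ell n^{-1/2}$ on $\mathcal E$. If it falls on the displayed $D$ in $\W=\W'D\W''$, the term is $\bar q^{-1}(\W'_{e\cdot}\circ dw)\W''$. Its norm is at most $\Gamma^\ell\|\W'\|_{\max}$ on $\mathcal E$. Therefore
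\begin{equation}\label{drow}
\tn{\,\|d\W_{e\cdot}\|\,}\le\Gamma^\ell\pi_{j-1}.
\end{equation}
By \eqref{c2}, $\tn{\W_{ee'}-\E\W_{ee'}}\le\Gamma^\ell\pi_{j-1}$ for all $e,e'$.

It remains to bound the means. If $e$ and $e'$ lie in different rows, change the signs of the row of $e$ and of a third row. This negates $\W_{ee'}$ and preserves its law. Columns are treated in the same way, so $\E\W_{ee'}=0$ for $e\ne e'$. Permuting rows and columns gives $\E\W_{ee}=\E\Tr\W/N$. For $j=1$ this is at most $\Gamma/n$ in absolute value. For $j\ge2$, write $\W=AD\W'$. Then
\[
\Tr\W=\sum_e\xi_e\,\langle\W'_{e\cdot},A_{\cdot e}\rangle .
\]
By \eqref{drow} and the bound on $dA$, the gradient of each inner product has $L^2$ norm at most $\Gamma^\ell\pi_{j-1}$. Since $\E\xi_e=0$, \eqref{c3} gives $|\E\Tr\W|\le N\Gamma^\ell\pi_{j-1}$.

Taking the maximum over the $N^2$ entries, we get $\pi_j\le\Gamma^\ell\pi_{j-1}$, with the same $\Gamma$ for all $j\le3\ell$. Thus $\pi_j\le\Gamma^{3\ell^2}n^{-1/2}=n^{-1/2+o(1)}$, and \eqref{drow} gives the second claim.
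\end{proof}

Call a random matrix \emph{decoupled} if its Frobenius norm is at most $\Gamma n$ and it has the form $\Xi(U,V,Y^k)$, where the Jacobian of $\Xi$ in its last argument, evaluated at $Y^k$, is a letter. For example, $E^0=M$ and $E^{k+1}=M-F(Y^k)$ are decoupled.

\begin{lemma}\label{lem:dec}
If $Z$ and $Z'$ are decoupled, then
\[
|\E\langle Z,DZ'\rangle|\le Nn^{-1/3},\qquad\big|\E\|DZ\|_F^2-\tau\,\E\|Z\|_F^2\big|\le Nn^{-1/3}.
\]
\end{lemma}
\begin{proof}
By \eqref{dY}, $\partial_eZ_e$ is a sum of at most $\ell+2$ terms $\pm\bar q^{-1}\W_{ee}E^s_e$, where $\W$ is a word. So $\max_e|\partial_eZ_e|$ has $L^2$ norm at most $\Gamma n^{-2/5}$, and the same holds for $Z'$. Using the bounds on $\|Z\|_F$ and $\|Z'\|_F$, we obtain
\[
\sum_e\|\partial_e(Z_eZ'_e)\|_{L^2}\le\Big(N\,\E\sum_e|\partial_e(Z_eZ'_e)|^2\Big)^{1/2}\le\Gamma Nn^{-2/5}.
\]
Apply \eqref{c3} with $\chi(w_e)=\xi_e$ for the first claim, and with $\chi(w_e)=\xi_e^2$ and $Z'=Z$ for the second.
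\end{proof}

We next bound the right side of \eqref{res}. The proof is a smooth version of a device that is familiar for Gaussian noise: one projects onto the row space of the $r$ rows that carry the signal.

\begin{lemma}\label{lem:dist}
If $\alpha_r\le1-\eps$, then
\[
\E\|Y^k-R_r(Y^k)\|_F^2\le\|M-M_r\|_F^2+(1-\alpha_r)\E\|W^k\|_F^2+2bN .
\]
\end{lemma}
\begin{proof}
Let $P$ be the projection onto the $r$ leading left singular vectors of $M$, and let $L:=(I-P)M=M-M_r$. For $Y\in\R^{m\times n}$ define
\[
G:=\Big(I+\frac{Y^\top PY}{bn}\Big)^{-1},\qquad H:=\frac{n-r}{\Tr G}\,G,\qquad\Xi(Y):=\big((I-P)Y+L\big)H-(1-\alpha_r)Y .
\]
Since $\Tr G\ge n-r\ge\eps n$, we have $0\preceq H\preceq G\preceq I$ and $\Tr H=n-r$.

We claim that $\Xi(Y^k)$ is decoupled. The bound on its norm is clear, and
\[
\Xi'(Y)Z=(I-P)ZH+\big((I-P)Y+L\big)\,H'(Y)[Z]-(1-\alpha_r)Z .
\]
The first term has trace $(m-r)(n-r)=(1-\alpha_r)N$. The second depends only on $PZ$ and takes values that are annihilated by $P$, so it has trace zero. Hence $\Tr\Xi'(Y)=0$.

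Now regard $\Xi/\sqrt n$ as a function of $(Y/\sqrt n,L/\sqrt n,P)$, with Frobenius norms throughout. Where $\|Y\|_2\le\Gamma\sqrt n$, the product rule and the resolvent identity bound its first two derivatives by $\Gamma$. The scalar $(n-r)/\Tr G$ causes no difficulty, because its first two derivatives are at most $\Gamma n^{-1/2}$ and it multiplies a matrix of norm at most $\Gamma\sqrt n$. On $\mathcal E$, a unit change of $(U,V,w)$ moves the three arguments by at most $\Gamma n^{-1/2}$. Off $\mathcal E$ the same computation gives bounds $n^C$. Thus $\Xi'(Y^k)$ is a letter, which proves the claim.

Write $Y=Y^k$ and $W=W^k$. By Ky Fan's minimum principle, $\|Y-R_r(Y)\|_F^2\le\langle Y,YH\rangle$. We have $\langle PY,PYH\rangle\le\Tr(Y^\top PYG)\le bnr\le bN$. Since $(I-P)Y=L+(I-P)W$,
\[
\langle(I-P)Y,(I-P)YH\rangle=\langle L,LH\rangle+\langle W,\Xi(Y)\rangle+(1-\alpha_r)\big(\langle W,M\rangle+\|W\|_F^2\big).
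\]
Here $\langle L,LH\rangle\le\|L\|_F^2$. By Lemma \ref{lem:dec}, the means of $\langle W,\Xi(Y)\rangle$ and $\langle W,M\rangle$ are at most $Nn^{-1/3}\le bN/2$.
\end{proof}

We can now prove convergence for an arbitrary spectrum. Put
\[
\gamma_r(q):=\frac{q}{(1-\alpha_r)(q-\alpha_r)} .
\]

\begin{theorem}\label{thm:rand}
Run FPDS with smoothed weights of mean $\bar q$, where $\eta\ge e^{-\ell}$, $e^{-\ell}\le b\le b_0$, and $b_0(\eps)$ is small enough. Then for all $k\le\ell$ and all $r$ with $\alpha_r\le\bar q-\eps$,
\[
\E\|X^k-M\|_F^2\le\lambda_r(\bar q)^k\|M\|_F^2+\gamma_r(\bar q)\|M-M_r\|_F^2+Cb^{1/3}N .
\]
\end{theorem}
\begin{proof}
Write $\alpha=\alpha_r$ and $\lambda=\lambda_r(\bar q)$, and let $\varrho_k:=\E\|E^k\|_F^2/N$ and $\beta:=\|M-M_r\|_F^2/N$. Both $\varrho_0$ and $\beta$ are at most $1$. Since $Y^k-F(Y^k)=E^{k+1}+W^k$, Lemma \ref{lem:dec} gives
\[
\E\|W^k\|_F^2/N=\tau\varrho_k+O(n^{-1/3}),\qquad\E\|Y^k-F(Y^k)\|_F^2/N=\varrho_{k+1}+\tau\varrho_k+O(n^{-1/3}).
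\]
Combining these with Theorem \ref{thm:res} and Lemma \ref{lem:dist}, we get
\[
\varrho_{k+1}+\tau\varrho_k\le\frac{\beta+(1-\alpha)\tau\varrho_k}{(1-\alpha)^2}+Cb^{1/3}(1+\varrho_k).
\]
As $\alpha\tau/(1-\alpha)\le\lambda$, this implies
\[
\varrho_{k+1}\le\lambda\varrho_k+\frac{\beta}{(1-\alpha)^2}+Cb^{1/3}(1+\varrho_k),\qquad\text{where}\quad1-\lambda=\frac{\bar q-\alpha}{(1-\alpha)\bar q}\ge\eps .
\]
For small $b_0$, the recursion first shows that $\varrho_k\le C$. Its last term is then at most $Cb^{1/3}$, and summing the geometric series proves the theorem.
\end{proof}

\begin{remark}
For $m=n$, $\bar q=1/2$ and $r=n/4$, we have $\alpha_r=7/16$, $\lambda_r=7/9$ and $\gamma_r=128/9$. Theorem \ref{thm:rand} has the same form as the bounds of \cite{GM} for an arbitrary matrix, with the degrees of freedom count in place of the restricted isometry condition.
\end{remark}

\section{FPDS with a Deterministic Pattern}
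In this section FPDS is run with $w=\one_\Omega$ and $\bar q=q\ge\eps$, so the algorithm itself is deterministic. We fix $k$ and $b$, and $K$ denotes constants that depend only on $\eps$, $k$ and $b$. Let $\varrho(\Omega):=\E\|X^k-M\|_F^2/N$, where the mean is over $(U,V)$ only.

\begin{lemma}\label{lem:approx}
For every $\delta>0$ there is $d=d(\eps,k,b,\delta)$ with the following property. For $n\ge d$ there is a polynomial $f$ of degree at most $d$, invariant under row and column permutations, such that $|f(\one_\Omega)-\varrho(\Omega)|\le\delta$ for all $\Omega$.
\end{lemma}
\begin{proof}
Call a map \emph{polynomial} if it has the form $Y\mapsto\sum_jp_j\,(YY^\top/n)^jY$, where the $p_j$ are polynomials in the numbers $n^{-1}\Tr(YY^\top/n)^i$, and all degrees and coefficients are bounded independently of $n$. The norm of its Jacobian is bounded by a fixed polynomial in $\|Y\|_2/\sqrt n$.

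For any $B$ and $\delta'>0$, some polynomial map is within $\delta'n$ of $F$, in Frobenius norm, on $\{\|Y\|_2\le B\sqrt n\}$. To see this, approximate $\phi$ in $C^1[-2B,2B]$ by an odd polynomial. This approximates both $h$ and $\Delta$. By Theorem \ref{thm:res}, $\Delta$ stays in a compact subinterval of $(0,\infty)$, and near this interval we approximate $1/\Delta$ by a polynomial.

We choose polynomial maps $F_0,\dots,F_{k-1}$ in turn. Let $\tilde X^j$ and $\tilde Y^j$ be the iterates obtained by using $F_i$ in place of $F$ at step $i$. We claim that, for each fixed $t\ge1$, the $L^{tn}$ norm of $\|\tilde Y^j\|_2/\sqrt n$ is bounded uniformly in $n$, $\Omega$ and $M_0$. Indeed, for unit vectors $x,y$ the variable $x^\top\tilde Y^jy$ has mean zero by the sign symmetry. Its gradient is bounded by a fixed polynomial in the numbers $\|\tilde Y^i\|_2/\sqrt n$ with $i<j$. The claim follows by induction from H\"older's inequality, \eqref{c1} and the net used for \eqref{good}. Thus there is $B_j$ such that $\|\tilde Y^j\|_2\le B_j\sqrt n$ with probability at least $1-e^{-n}$. We choose $F_j$ to approximate $F$ within $\delta'n$ on this ball.

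When all these norm bounds hold, Proposition \ref{prop:smooth} gives
\[
\|\tilde X^{j+1}-X^{j+1}\|_F\le\delta'n+K\|\tilde X^j-X^j\|_F
\]
as long as the last norm is at most $n$. Here $K$ comes from the Lipschitz constant of $F$, so it does not depend on $\delta'$. On the exceptional event, all iterates are bounded by a fixed power of $n$. Hence $f(\one_\Omega):=\E\|\tilde X^k-M\|_F^2/N$ is within $\delta$ of $\varrho(\Omega)$ if $\delta'$ is small and $n$ is large. It is a polynomial of bounded degree in $\one_\Omega$, and it is invariant by the symmetry of Section 4.
\end{proof}

\begin{theorem}\label{thm:det}
Fix $k$ and $b\le b_0$, where $b_0(\eps)$ is small enough. There is $\theta=\theta(\eps,k,b)>0$ such that the following holds for $n\ge1/\theta$. Let $\Omega$ be any pattern with
\begin{equation}\label{quasi}
\|\one_\Omega-q\one\|_2\le\theta n,
\end{equation}
and let $M$ follow the random orthogonal model with arbitrary singular values. Then, with probability at least $1-e^{-\theta n^2}$, FPDS satisfies
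\[
\|X^k-M\|_F^2\le\lambda_r(q)^k\|M\|_F^2+\gamma_r(q)\|M-M_r\|_F^2+Cb^{1/3}N
\]
for all $r$ with $\alpha_r\le q-\eps$.
\end{theorem}
\begin{proof}
Denote the right side of this inequality by $\mathcal BN$. By Lemma \ref{lem:fixed} and \eqref{c1}, $\E(E^j_e)^2\le K$ for every $e$, every $j\le k$ and every fixed choice of $w$ and $\bar q$. For two such choices, distinguished by primes,
\[
Y^j-Y'^j=(\xi-\xi')\circ E^j+\xi'\circ(E^j-E'^j).
\]
Induction on $j$ gives $\E\|E^k-E'^k\|_F^2\le K\|\xi-\xi'\|_F^2$.

We apply this to a Bernoulli$(q)$ pattern $\Omega'$, once with weights $\one_{\Omega'}$ and once with its smoothed weights. Then $\E\|\xi-\xi'\|_F^2\le C\eta N$. Take $\eta$ small in terms of $\eps$, $k$ and $b$. Theorem \ref{thm:rand}, used with $\eps/2$, now gives $\E\varrho(\Omega')\le\mathcal B$ for a suitable $C$.

Next take the polynomial $f$ of Lemma \ref{lem:approx} with $\delta=b$. By Lemma \ref{lem:fixed}, $|f|\le K$. So Proposition \ref{prop:poly} gives $\varrho(\Omega)\le\E\varrho(\Omega')+3b$ when $\theta$ is small.

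Finally, $\|E^k\|_F^2/N$ is a $K/n$-Lipschitz function of $(U,V)$. By \eqref{c1} with $t=\theta n^2$ and $\theta$ small, it exceeds $\varrho(\Omega)+b$ with probability at most $e^{-\theta n^2}$. This event does not depend on $r$, and the term $4b$ is absorbed by increasing $C$.
\end{proof}

\begin{remark}
Let $m=n$ be prime, and let $\Omega$ consist of the pairs $(i,j)$ for which $i-j$ is a nonzero square modulo $n$. Then $\|\one_\Omega-\frac12\one\|_2\le\sqrt n$. Theorem \ref{thm:det} gives recovery to any fixed accuracy from this explicit pattern for all ranks up to $(1-1/\sqrt2-\eps)n$. The results of \cite{BJ,HSS} hold for worst-case incoherent or bounded matrices rather than random ones, but on this pattern they stop at rank $O(\sqrt n)$.
\end{remark}

\section{FPDS with Hard Thresholding}
We now show that a random pattern allows exact recovery. Here $M$ has rank $r$ and $\Omega$ is Bernoulli$(q)$, and we assume that
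\begin{equation}\label{hyp}
q\ge\alpha_r+\eps,\qquad\sigma_r(M)\ge\sqrt n/\kappa,\qquad\text{where}\quad\kappa:=\exp\big((\log n)^{1/6}\big).
\end{equation}
Let $q_2:=1/\log n$, and define $q_1$ by $(1-q_1)(1-q_2)=1-q$. Assign each element of $\Omega$ independently to $\Omega_1$ only, to $\Omega_2$ only, or to both, with probabilities proportional to $q_1(1-q_2)$, $(1-q_1)q_2$ and $q_1q_2$. Then $\Omega_1$ and $\Omega_2$ are independent Bernoulli patterns with parameters $q_1$ and $q_2$.

\begin{algorithm}[FPDS with Hard Thresholding]\label{alg:2}
Set $\zeta:=\sqrt n/\kappa^2$.
\begin{enumerate}
\item Run FPDS for $k=\lfloor\ell\rfloor$ iterations, with $b=e^{-\ell}$ and the smoothed weights of $\Omega_1$ for $\eta=1/\log n$.
\item Set $\hat X:=X^k+q_2^{-1}P_{\Omega_2}(M-X^k)$. Let $\hat r$ be the number of singular values of $\hat X$ that exceed $\zeta$, and set $Z^0:=R_{\hat r}(\hat X)$.
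\item For $j=0,1,\dots$ set
\[
A^j:=Z^j+P_\Omega(M-Z^j),\qquad Z^{j+1}:=R_{\hat r}\big(A^j-S_\zeta(A^j-\hat X)\big).
\]
\end{enumerate}
\end{algorithm}

Step 3 is the iterative hard thresholding of \cite{GM}, with an added projection onto the spectral norm ball of radius $\zeta$ around $\hat X$. Its local behavior is governed by the restriction of $P_\Omega$ to the tangent space $T$ at $M$ (see, e.g., \cite{VCR}). Recall that $P_TZ=Z-(I-P)Z(I-P')$, where $P$ and $P'$ project onto the column and row spaces of $M$.

In Step 1 we have $\bar q\ge\alpha_r+\eps/2$. So Section 4 applies with $\eps/2$ in place of $\eps$, and $\lambda:=\lambda_r(\bar q)\le1-\eps/2$.

\begin{lemma}\label{lem:inj}
With probability at least $1-n^{-4}$, we have $\|Z\|_F\le(\log n)^3\|P_\Omega Z\|_F$ for all $Z\in T$.
\end{lemma}
\begin{proof}
Let $Q:=(P_T-\alpha_rI)/(1-\alpha_r)$ and $\varsigma:=\alpha_r/(1-\alpha_r)$. Then $Q$ is a letter with trace zero, it is the identity on $T$, and $Q^2=\varsigma I+(1-\varsigma)Q$. The words $\W_j:=(QD)^jQ$ therefore satisfy
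\[
\|\W_{j+1}\|_F^2=\varsigma\sum_e\xi_e^2\,\|(\W_j)_{e\cdot}\|_2^2+(1-\varsigma)\Tr\W_{2j+2}.
\]
Let $c_j:=\E\|\W_j\|_F^2/N$, so that $c_0=\varsigma$. We have $\|\W_j\|\le C^{j+1}$ and $\varsigma\tau\le\lambda$. Lemma \ref{lem:word} and \eqref{c3} give $c_{j+1}\le\lambda c_j+n^{-1/3}$ for $j<k$. By symmetry, every row of $\W_j$ has mean squared norm $c_j$. By Lemma \ref{lem:word} and \eqref{c2}, with probability at least $1-n^{-5}$,
\[
\|(\W_j)_{e\cdot}\|_2\le C(\lambda^{j/2}+n^{-1/6})\qquad\text{for all $e$ and all $j\le k$}.
\]
For $Z\in T$ we have $\W_jZ+\W_{j+1}Z=\W_j(I+D)Z=\bar q^{-1}\W_j(w\circ Z)$. Telescoping gives
\[
Z=\bar q^{-1}\sum_{j<k}(-1)^j\W_j(w\circ Z)+(-1)^k\W_kZ ,
\]
and hence
\begin{equation}\label{lev}
|Z_e|\le C\|P_{\Omega_1}Z\|_F+e^{-c\ell}\|Z\|_F\qquad\text{for all $e$ and all $Z\in T$}.
\end{equation}

Let $S\subset T$ be spanned by the eigenvectors of $P_TP_{\Omega_1}|_T$ with eigenvalue at most $(\log n)^{-4}$. By \eqref{lev}, $Z_e^2\le C(\log n)^{-4}\|Z\|_F^2$ for $Z\in S$. The pattern $\Omega_2$ is independent of $S$. Theorem \ref{thm:tropp}(b) thus shows that $\|P_{\Omega_2}Z\|_F^2\ge\frac12q_2\|Z\|_F^2$ for all $Z\in S$, with probability at least $1-N\exp(-c\log^3n)$.

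Write any $Z\in T$ as $Z'+Z''$ with $Z'\in S$ and $Z''\perp S$. Then
\[
\|Z''\|_F\le(\log n)^2\|P_{\Omega_1}Z\|_F,\qquad\|Z'\|_F\le\sqrt{2\log n}\,\big(\|P_{\Omega_2}Z\|_F+\|Z''\|_F\big),
\]
and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\|W\|_2\le\delta\sigma_r(M)$ with $\delta\le1/3$, and let $E:=R_r(M+W)-M$. Then
\[
\|E\|_F\le\frac{\|W\|_F}{1-\delta},\qquad\|E-P_TE\|_F\le3\delta\|E\|_F .
\]
\end{lemma}
\begin{proof}
Let $X:=M+E$ and $B:=W-E$. Then $B^\top X=0$ and $XB^\top=0$. Weyl's inequality gives $\|B\|_2\le\|W\|_2$ and $\sigma_r(X)\ge(1-\delta)\sigma_r(M)$. Using the pseudoinverse identity $M=MM^\dagger M$, we find
\[
|\langle B,E\rangle|=|\langle B,M\rangle|=|\Tr(B^\top EM^\dagger E)|\le\delta\|E\|_F^2 .
\]
So $\langle W,E\rangle\ge(1-\delta)\|E\|_F^2$, which proves the first bound. The second follows from
\[
E-P_TE=(I-P)XX^\dagger X(I-P')=(I-P)EX^\dagger E(I-P')
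\]
and $\|E\|_2\le2\delta\sigma_r(M)$.
\end{proof}

\begin{theorem}\label{thm:exact}
Let $M$ have rank $r$ and follow the random orthogonal model, let $\Omega$ be Bernoulli$(q)$, and suppose that \eqref{hyp} holds. Then, with probability at least $1-n^{-3}$, Algorithm \ref{alg:2} finds $\hat r=r$ and satisfies
\[
\|Z^j-M\|_F\le\big(1-(\log n)^{-7}\big)^j\,\|M\|_F\qquad\text{for all }j\ge0 .
\]
\end{theorem}
\begin{proof}
Theorem \ref{thm:rand} gives $\E\|E^k\|_F^2\le e^{-c\ell}N$. By symmetry, each row and each column of $E^k$ has mean squared norm at most $e^{-c\ell}n$. The differential of $E^k$ has norm at most $\Gamma$ on $\mathcal E$. So by \eqref{c2} and \eqref{good}, with probability at least $1-n^{-5}$, all rows and columns of $E^k$ have squared norm at most $2e^{-c\ell}n$, and all its entries are at most $\Gamma$ in absolute value.

Now $\hat X-M=(q_2^{-1}P_{\Omega_2}-I)E^k$, and $\Omega_2$ is independent of $E^k$. Apply Theorem \ref{thm:tropp}(a) with $v=2e^{-c\ell}n/q_2$, $B=\Gamma/q_2$ and $t=\zeta$. Since $\kappa\log n=e^{o(\ell)}$, we get $\|\hat X-M\|_2\le\zeta$ with probability at least $1-n^{-4}$. We assume from now on that this bound and the conclusion of Lemma \ref{lem:inj} hold. Then $\hat r=r$, because $\sigma_r(M)>2\zeta$.

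The map $A\mapsto A-S_\zeta(A-\hat X)$ is the Euclidean projection onto the convex set $\{A:\|A-\hat X\|_2\le\zeta\}$, which contains $M$. Hence every $Z^j$ has the form $R_r(M+W)$ with $\|W\|_2\le2\zeta$, and Lemma \ref{lem:local} applies with $\delta=2/\kappa$. For $E:=Z^j-M$, Lemmas \ref{lem:inj} and \ref{lem:local} give
\[
\|P_\Omega E\|_F\ge\frac{\|P_TE\|_F}{(\log n)^3}-\|E-P_TE\|_F\ge\frac{\|E\|_F}{2(\log n)^3}.
\]
We have $A^j-M=(I-P_\Omega)E$, and the projection does not increase the distance to $M$. Therefore
\[
\|Z^{j+1}-M\|_F\le\frac{\big(1-\frac14(\log n)^{-6}\big)^{1/2}}{1-2/\kappa}\,\|E\|_F\le\big(1-(\log n)^{-7}\big)\|E\|_F .
\]
Finally, $\|Z^0-M\|_F\le2\zeta\sqrt{2r}\le\|M\|_F$.
\end{proof}

\begin{remark}
Algorithm \ref{alg:2} does not depend on $\eps$. At a fixed sampling ratio and aspect ratio, it therefore recovers ranks up to $(1-o(1))r_{\max}$. By Proposition \ref{prop:lower}(a), this cannot be improved for generic singular values.
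\end{remark}

\section{Practical Issues}
An iteration of FPDS costs one SVD and $O(m^2)$ operations to evaluate $h$ and $\Delta$. Algorithm \ref{alg:2} reaches relative error $\mathit{tol}$ with $O((\log n)^7\log(2/\mathit{tol}))$ SVDs. The algorithms need $q$ and the scale fixed in Definition \ref{def:model}, but not the rank. Independent Gaussian noise on the entries is covered by Theorems \ref{thm:rand} and \ref{thm:det}, since the noisy matrix is again rotationally invariant and one can condition on its singular values.

The results have limits. They are asymptotic, the parameters were chosen to keep the proofs short, and we report no numerical experiments. The margin $\eps$ is additive, so the theorems are sharp when $r$ is proportional to $n$ but not when $r=o(n)$. For deterministic patterns we prove recovery to any fixed accuracy, not exact recovery. We do not know whether the bound on the condition number in \eqref{hyp} can be removed. Finally, the theorems concern FPDS, and they leave open whether FPCA itself attains $r_{\max}$.

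\section*{Appendix}

{\bf Proof of Proposition \ref{prop:lower}.} Let $d:=\alpha_rN$.

(a) The rank-$r$ manifold is analytic and has dimension $d$. Outside a null set, $P_\Omega$ has locally constant rank less than $d$ on it, so it is a coordinate projection in suitable charts. The set of recovered matrices meets each fiber in at most one point. It is therefore null by Fubini's theorem.

(b) Let $Z_1,Z_2,Z_3$ be standard Gaussian matrices of sizes $r\times r$, $r\times(n-r)$ and $(m-r)\times r$. Condition them to have spectral norms at most $3\sqrt n$, an event of probability $1-o(1)$. Put
\[
A:=Z_1+4\sqrt nI,\qquad L:=\frac1{30}\begin{pmatrix}A&Z_2\\Z_3&Z_3A^{-1}Z_2\end{pmatrix}.
\]
Then $\rank L=r$ and $\|L\|_2\le\frac34\sqrt n$. The $d$ Gaussian entries have a bounded joint density and $d\ge\eps N$. So $L$ lies in any given Frobenius ball of radius $t\sqrt N$ with probability at most $(Ct)^d$.

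Let $M:=ULV^\top+\sigma G$, where $G$ is an independent standard Gaussian matrix and $\sigma\le1/12$. Given $L$ and $U^\top GV$, and outside an event of probability $o(1)$, this matrix follows Definition \ref{def:model} and has $\|M-M_r\|_F^2\le2\sigma^2N$. A decoder as in (b), with $\delta=\sigma^2$, would locate $L$ from $(P_\Omega M,U,V)$ to within $C\sigma\sqrt{\gamma N}$, with probability at least $1-\eps/2$. Fano's inequality and the capacity of the Gaussian channel bound the mutual information from both sides:
\[
(1-\eps/2)\,d\log\frac1{C\sigma\sqrt\gamma}-\log2\le I(L;P_\Omega M\mid U,V)\le\frac{|\Omega|}2\log(1+\sigma^{-2}).
\]
Since $(1-\eps/2)d\ge|\Omega|+\eps N/2$, this is false when $\sigma$ is small in terms of $\eps$ and $\gamma$. \hfill$\Box$

\medskip
{\bf Proof of Proposition \ref{prop:poly}.} We may take $f$ to be multilinear, and then $|f|\le1$ on $[0,1]^{m\times n}$. Let $\mathsf H$ range over the isomorphism classes of bipartite graphs with a row side and a column side, at most $d$ edges and no isolated vertices. The empty graph is included. Let $t(\mathsf H,w)$ be the average of $\prod_{(u,v)\in\mathsf H}w_{\iota(u)\iota(v)}$ over all maps $\iota$ of the two sides into the rows and the columns. Let $t_0(\mathsf H,w)=t(\mathsf H,w)+O(1/m)$ be the average over injective maps. By invariance, $f=\sum_{\mathsf H}c_{\mathsf H}\,t_0(\mathsf H,\cdot)$.

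We claim that the $c_{\mathsf H}$ are bounded in terms of $d$ for large $m$. Otherwise, take a sequence with $m\to\infty$ and $\max|c_{\mathsf H}|\to\infty$. Divide by this maximum, and evaluate $f$ on matrices that are constant on the cells of a $d\times d$ grid of nearly equal blocks. Passing to a subsequence gives a nontrivial relation $\sum c'_{\mathsf H}t(\mathsf H,z)=0$ for all $z\in[0,1]^{d\times d}$. Choose $\mathsf H$ with $c'_{\mathsf H}\ne0$ and as many vertices as possible, and label each of its sides by distinct elements of $\{1,\dots,d\}$. The monomial $\prod_{(u,v)\in\mathsf H}z_{uv}$ occurs in $t(\mathsf H',z)$ only if $\mathsf H'$ maps onto $\mathsf H$ bijectively on edges. Such an $\mathsf H'$ equals $\mathsf H$ or has more vertices. So this monomial has a nonzero coefficient in the relation, a contradiction.

Finally, replace the factors in $t(\mathsf H,\one_\Omega)$ by $q$, one at a time. If the images of all other vertices are fixed, each replacement changes the average by $x^\top(\one_\Omega-q\one)y/N$ for some $x\in[0,1]^m$ and $y\in[0,1]^n$. Hence, if $\mathsf H$ has $j$ edges,
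\[
|t(\mathsf H,\one_\Omega)-q^j|\le dN^{-1/2}\|\one_\Omega-q\one\|_2 .
\]
Since $\E t_0(\mathsf H,\one_{\Omega'})=q^j$, the proposition follows. \hfill$\Box$

\medskip
{\bf Proof of Proposition \ref{prop:smooth}.} Equivariance is clear from \eqref{F}. Let
\[
\mathbf Y:=\frac1{\sqrt n}\begin{pmatrix}0&Y\\Y^\top&0\end{pmatrix},\qquad c_t:=\frac1n\Tr\cos(t\mathbf Y)=a+2\int\cos(tx)\,d\nu,
\]
and let $\Sigma_t$ be the upper right block of $n^{-1/2}\sin(t\mathbf Y)$. We have $\phi(x)=\int_0^\infty e^{-bt}\sin(tx)\,dt$, and so $h(x)=\int_0^\infty e^{-bt}c_t\sin(tx)\,dt$. The divided difference of $\sin(tx)$ is $\int_0^t\cos(sx+(t-s)y)\,ds$. Therefore
\begin{gather*}
Y-F(Y)=m\int_0^\infty e^{-bt}\,\frac{c_t}{\Delta}\,\Sigma_t\,dt,\\
\Delta=\frac14\int_0^\infty e^{-bt}c_t\int_0^t(c_s-a)(c_{t-s}+a)\,ds\,dt .
\end{gather*}
In particular, $F$ is smooth.

Say that a scalar or matrix function of $Y$ has \emph{size} $B$ if its derivatives of orders $0$, $1$ and $2$ are bounded, in Frobenius norms, by $B$, $Bn^{-1}$ and $Bn^{-3/2}$. By Duhamel's formula, $n^{-1/2}e^{\mathrm it\mathbf Y}$ has size $C(1+t)^2$. Hence so do $\Sigma_t$ and $c_t$. Sizes multiply under products, up to a constant factor. Using the bound on $1/\Delta$ in Theorem \ref{thm:res}, we see that $\Delta$, $1/\Delta$ and $(Y-F(Y))/m$ all have size $(2\rho/b)^C$. This proves the bounds on $F'$ and $F''$.

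In the trace of the Jacobian of $Y-F(Y)$, the terms in which $c_t/\Delta$ is differentiated contribute at most $(2\rho/b)^C$. The remaining terms give $m/(n\Delta)$ times the divergence of $Y\mapsto\sqrt n\sum_ih(x_i)u_iv_i^\top$, computed with $h$ held fixed. By \cite{CST}, for distinct positive singular values this divergence is
\[
\sum_ih'(x_i)+(n-m)\sum_ih[x_i,0]+\frac12\sum_{i\ne j}\big(h[x_i,x_j]+h[x_i,-x_j]\big),
\]
and the formula extends to all $Y$ by continuity. It differs from $n^2\Delta$ only in the terms with $i=j$, hence by at most $2m\sup|h'|\le4m/b^2$. So the Jacobian of $Y-F(Y)$ has trace $N+O((2\rho/b)^Cn)$, which is the bound on $\Tr F'(Y)$. \hfill$\Box$

\end{document}
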